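\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[]{Complex bounds for primitive renormalizations with several critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial of degree $d$ whose critical values lie in a cycle of pairwise disjoint small Julia sets. We prove that the modulus of the corresponding renormalization is bounded from below in terms of $d$ alone, and extend this to a class of transcendental entire functions. It follows that every nest of primitive renormalizations of a holomorphic map has complex bounds, whatever the combinatorics and the number of critical points, and that its deep small Julia sets are locally connected.
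\end{abstract}

\maketitle

\section{Introduction}
Let $f$ be a holomorphic map of one complex variable, for instance a polynomial, a rational or an entire function. A proper holomorphic map $F:U'\to U$ of degree at least $2$ between topological disks $U'\Subset U$ is called {\it polynomial-like} \cite{DH}. Its {\it modulus} is the modulus of the annulus $U\setminus\overline{U'}$, and its {\it filled Julia set} $K_0$ consists of the points that never leave $U'$. If $F$ is a restriction of $f^p$ and $K_0$ is connected, then $F$ is a {\it renormalization} of period $p$, and the sets $K_j=f^j(K_0)$ are its {\it small Julia sets}. The renormalization is {\it primitive} if $K_0,\dots,K_{p-1}$ are pairwise disjoint.

A sequence of renormalizations has {\it complex bounds} if the domains can be chosen so that the moduli stay away from zero. Since the work of Sullivan \cite{Su}, such bounds have been the main input for results on local connectivity, rigidity and convergence of renormalization. They can fail when small Julia sets touch \cite{So}. The problem addressed here is whether they hold for all primitive renormalizations of maps with several critical points.

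To state the main result, let $f$ be a polynomial of degree at least $2$ or a transcendental entire function. Let $K_j$, $j\in\Z/p\Z$, $p\ge2$, be pairwise disjoint full continua, none of them a point, such that $K_j$ is a component of $f^{-1}(K_{j+1})$. Put $K=\bigcup_jK_j$. We say that this cycle has {\it complexity at most $N$} if
\begin{enumerate}
\item[(i)] $f$ has at most $N$ singular values in $\C$, and all of them lie in $K$;
\item[(ii)] whenever $V$ is a Jordan domain with $V\cap K=K_j$, each component of $f^{-1}(V)$ is mapped onto $V$ properly with degree at most $N$.
\end{enumerate}
We prove:
\begin{theorem}\label{main}
For every $N$ there is $\mu(N)>0$ as follows. If the cycle has complexity at most $N$, then each $K_j$ is the filled Julia set of a polynomial-like restriction $f^p:U'\to U$ of modulus at least $\mu(N)$, with $U\cap K=K_j$.
\end{theorem}
For a polynomial of degree $d$, condition (ii) holds with $N=d$. Hence:
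\begin{coro}
Let a polynomial of degree $d$ have a primitive renormalization of period $p\ge 2$ whose small Julia sets contain all critical values. Then the domains can be chosen so that the modulus is at least $\mu(d)$.
\end{coro}
Theorem \ref{main} applies also to $a\cos z+b$, with $N=2$, when the two critical values lie in different sets $K_j$.

Complex bounds are known for real maps. For several critical points this is due to Smania \cite{Sm} in the case of bounded combinatorics, and to Shen \cite{Sh} and Clark, van Strien and Trejo \cite{CST} in general. These proofs rest on real bounds. The results for non-real infinitely renormalizable maps that we found in the literature concern one critical point and restrict the combinatorics. They cover high type \cite{L}, bounded primitive type \cite{K}, types away from the main molecule \cite{KL3}, ``elephant eyes'' \cite{KL4}, parabolically bounded primitive type \cite{KKL}, and bounded type \cite{DL}. See \cite{D} for a survey. Theorem \ref{main} does not exclude one critical point, but our subject is the multicritical case.

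For a single map, no assumption on the critical points is needed:
\begin{theorem}\label{nest}
Let $f$ be a holomorphic map, and let $K^1\supset K^2\supset\cdots$ be the filled Julia sets of primitive renormalizations of $f$ with periods $p_1<p_2<\cdots$. Put $J_\infty=\bigcap_n\bigcup_{j}f^j(K^n)$. Then:
\begin{enumerate}
\item these renormalizations have complex bounds;
\item $\max_j\diam f^j(K^n)\to0$, so that $J_\infty$ is a Cantor set;
\item $K^n$ is locally connected for all large $n$.
\end{enumerate}
If $f$ is a polynomial with all critical values in $J_\infty$, then its Julia set is locally connected.
\end{theorem}
\begin{remark}
The map may have further renormalizations, of any kind, between the given ones. For polynomials of higher degree, local connectivity in the non-renormalizable case is a theorem of Kozlovski and van Strien \cite{KvS}. For quadratic polynomials, the passage from complex bounds to local connectivity is due to Hu and Jiang, see \cite{J}.
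\end{remark}

The proof shares two elementary facts with that of Levin and Przytycki \cite{LP}. A quadratic polynomial is one-to-one on each small Julia set but the critical one, while every passage through the latter doubles the number of preimages. They play these two facts against the topology of the plane to exclude hyperbolic sets in $J_\infty$. We use the same two facts to exclude long narrow channels between small Julia sets. Injectivity yields a path from a critical small Julia set to infinity that runs along channels of controlled total size (Section \ref{comb}). Doubling yields too many preimages of this path as soon as a channel swallows a preimage of some $K_j$ (Section \ref{proof1}).

The near-degenerate setting, annular covers, and the final contradiction with an invariant arc are ideas of Kahn \cite{K}. Comparing total weights before and after a pull-back, with errors linear in the period, is done in \cite{KL4}. Section \ref{reg} uses the Quasi-Additivity Law and the passage to a Galois covering from \cite{KL}.

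\section{Preliminaries}\label{prel}
Until the end of Section \ref{proof1}, $f$ and $K$ are as in Theorem \ref{main}.

{\bf (A)}. The {\it width} of a family of curves is the inverse of its extremal length. A flat rectangle $I\times(-1,1)$ is foliated by {\it leaves} $\{x\}\times(-1,1)$, and sets of leaves are measured by $dx$. The Cauchy--Schwarz inequality gives the following.

(A1) If each leaf from a set of measure $m$ has length at least $l$ inside a set $X$, in some conformal metric, then $X$ has area at least $ml^2/2$ in this metric.

A {\it band} of width $a$ is a subrectangle $I'\times(-1,1)$ with $|I'|=a$. Applying (A1) to the flat metric of a band, we get:

(A2) The leaves of any system of disjoint flat rectangles that cross a given band of width $a$, from one vertical side to the other, have total measure at most $4/a$.

{\bf (B)}. Let $S=\C\setminus K$ and $S_s=f^{-s}(S)$. By (i), $f^s:S_s\to S$ is a covering. Components of $f^{-s}(K)$ are called {\it $s$-pieces}. They are full continua, and each $s$-piece is an $(s+1)$-piece. In particular $S_s$ and $S$ coincide near $K$.

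Let $d_j$ be the degree of $f$ near $K_j$ and $D=\prod_jd_j$. We call $j$ {\it critical} if $d_j>1$. At most $N$ indices are critical, so $D\le N^N$. A piece is mapped univalently until the step at which it enters $K$. Therefore $f^s$ has degree at most $ND^n$ near any $s$-piece if $s\le np$.

We have $S_1\ne S$. Otherwise $f$ would be a polynomial of some degree $d$ with $d_j=d$ for all $j$, which gives $p(d-1)\le d-1$.

{\bf (C)}. Let $\A_j$ be the covering of $S$ corresponding to a loop around $K_j$. We identify it with a cylinder $(\R/W_j\Z)\times(0,1)$ whose bottom is the end at $K_j$. Its double is $\hat\A_j=(\R/W_j\Z)\times(-1,1)$. The middle circle of $\hat\A_j$ is a geodesic of hyperbolic length $\pi W_j/2$.

Define $\A^s_j$ and $\hat\A^s_j$ in the same way for $S_s$. The cylinder $\A^1_j$ covers $\A_{j+1}$ with degree $d_j$, so its circumference is $d_jW_{j+1}$. For $s\ge1$ the inclusion $S_s\subset S$ lifts, and extends by reflection, to a holomorphic map
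$$\iota_s:\hat\A^s_j\to\hat\A_j .$$
It is a homeomorphism between the middle circles, and it omits all lifts of $S\setminus S_s$. By the Schwarz lemma, $W_j<d_jW_{j+1}$. Hence $D\ge2$, and we number the cycle so that $0$ is critical. Putting $W=\max_jW_j$, we obtain
\begin{equation}\label{gain}
W/D\le W_j\le W,\qquad \sum_j(d_jW_{j+1}-W_j)\le N^2W.
\end{equation}
Our aim is to bound $W$ in terms of $N$.

{\bf (D)}. By the Jenkins--Strebel theorem on prescribed heights \cite[Theorem 21.1]{St}, $S$ carries a holomorphic quadratic differential, with at most a simple pole at $\infty$, whose regular horizontal trajectories fill $p$ cylinders $A_j$ of height $1$, with $A_j$ adjacent to $K_j$. We call $A_j$ the {\it collar} and $V_j=K_j\cup A_j$ the {\it cell} of $K_j$. Height in a collar is measured from $K_j$. Let $L_j$ be the circumference of $A_j$.

The complement of the cells in $\hat\C$ is a connected graph $\Gamma$. Its vertices are $\infty$ and the zeros of the differential, so all finite vertices have valence at least $3$. By Euler's formula $\Gamma$ has at most $3p$ edges. Each edge has two {\it sides}, and each side belongs to a cell.

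An open edge $e$ of length $|e|$ is the middle line of a flat rectangle $R(e)=e\times(-1,1)\subset S$. These rectangles are disjoint. Their leaves are proper arcs in $S$ with both ends tending to $K$. By the Gauss--Bonnet formula the leaves are essential, and leaves over different edges are not properly homotopic.

The collar $A_j$ lifts to $\A_j$, and the leaves starting at $K_j$ lift to disjoint arcs joining the two ends of $\A_j$. Hence
\begin{equation}\label{LW}
W_j\le L_j\le2W_j.
\end{equation}

Pulling this structure back by $f^s$, we get the graph $\Gamma_s$ and we speak of $s$-edges, $s$-cells, $s$-collars, $s$-rectangles, $s$-leaves, $s$-length and $s$-area. Each $s$-cell contains exactly one $s$-piece. The $s$-leaves are essential in $S_s$, and those over different $s$-edges are not properly homotopic. For $z\in S_s$, let $\xi_s(z)$ be the horizontal distance from $z$ to the vertical sides of its $s$-rectangle. This function is $1$-Lipschitz in the $s$-metric. The word ``leaf'' without a prefix refers to $s=0$.

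\section{Regularity}\label{reg}
We say that a leaf is {\it $s$-regular} if $\xi_s>13$ at all points where it meets $\Gamma_s$. Thus it crosses only long $s$-edges, and does so far from their ends.

\begin{prop}\label{regular}
Given $n\ge1$ and $\eps>0$, there is $W_*=W_*(N,n,\eps)$ as follows. If $W\ge W_*$, there is a cell $V_i$ with at most $24$ sides such that, for the rectangle $R$ over its longest side and for every $s\le np$, the leaves of $R$ that are not $s$-regular have measure at most $\eps W$.
\end{prop}

We use two known results. Let $\Sigma$ be a compact Riemann surface with boundary. Let $I_1,\dots,I_l$ be {\it islands}, that is, disjoint compact subsurfaces of its interior with smooth boundaries. Denote by $X$ the width of the family of curves joining $\bigcup I_j$ to $\partial\Sigma$. Denote by $Y$ the sum over $j$ of the widths of the families joining $I_j$ to $\partial\Sigma$, where curves may pass through other islands. Denote by $Z$ the sum over $j$ of the widths of the families joining $I_j$ to $\partial\Sigma\cup\bigcup_{k\ne j}I_k$.

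\begin{theorem}[Quasi-Additivity Law \cite{KL}]\label{QA}
There is $\kappa$, depending only on $-\chi(\Sigma)$ plus the number of boundary curves of the islands, such that $Y\ge\kappa$ implies $Y^2\le2XZ$.
\end{theorem}

\begin{theorem}[\cite{LT}]\label{sep}
For every $\delta>0$ there is $M$ such that any planar graph with $p$ vertices has a set of at most $\delta p$ vertices whose removal leaves components with at most $M$ vertices each.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{regular}]
Put $t=np$ and $G=f^t$. A small $\delta>0$ will be chosen in (c), and we assume $W\ge6/\delta$. In this proof, ``bounded'' means bounded in terms of $N,n,\delta$.

(a) Delete the cells with more than $1/\delta$ sides. There are at most $6\delta p$ of them. By Theorem \ref{sep}, applied to the dual graph of $\Gamma$, we can delete at most $\delta p$ further cells so that the remaining ones fall into connected {\it clusters} of bounded size. For a cluster $\CC$, let $\Omega_\CC$ be the union of its cells and of the open edges with both sides in $\CC$.

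For $b\in\CC$, let $R_b$ be the rectangle over the longest side of $V_b$, with leaves oriented away from that side's end at $K_b$. Put $k=\lceil1/\delta\rceil$. Call a leaf of $R_b$ {\it good} if it stays in $G^{-1}(\Omega_\CC)$ and meets fewer than $k$ distinct $t$-edges. Let $y_b$ be the measure of the other, {\it bad}, leaves.

Consider the $t$-cells that can be reached from the $t$-cell of $K_b$, inside $G^{-1}(\Omega_\CC)$, by crossing at most $k$ edges. Let $\Omega'_b$ be their union, together with the $t$-edges having both sides in these cells. By (B), $\Omega'_b$ has a bounded number of cells and sides. It contains all good leaves.

(b) Fix $\CC$. We extend the map $G$ from the disjoint union of the $\Omega_b'$, $b\in\CC$, to a branched covering $T\to\Omega_\CC$ of bounded degree $m$. First add copies of cells, mapped with degree one, to make the degree equal to $m$ over every cell. Each of the two sides of an edge in $\Omega_\CC$ now has $m$ lifts. Some of these are already glued in pairs, and we glue the rest in pairs arbitrarily. There is no compatibility condition, because $\Omega_\CC$ contains no vertices.

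Let $\hat\Omega\to\Omega_\CC$ be the covering whose fibers are the orderings of the fibers of $T$, completed over the branch points. It has degree $m!$ and comes with $m$ projections onto $T$. Its {\it cells} and {\it edges} are the components of the preimages of cells and edges. Each of its cells over $V_b$ is mapped, by one of the projections, onto the $t$-cell of $K_b$ in $\Omega'_b$.

A cell $V_b$ contains at most $Nn$ critical values of $G$, all in $K_b$. So the monodromy group of $T$ over $V_b$ has $Nn$ generators, and its orbits have at most $ND^n$ points. Up to isomorphism there are finitely many such groups. Hence every cell of $\hat\Omega$ covers its image with degree at most $q=q(N,n)$. Note that $q$ does not depend on $\delta$.

(c) In each cell of $\hat\Omega$, take as an island the complement of the part of its collars of height greater than $1/2$. Remove each edge of $\hat\Omega$ independently with probability $\delta$. What remains is an open surface of bounded topological type. Let $\Sigma$ be a compact core of it that contains the islands and all points at flat distance at least $1/4$ from its ends. Apply Theorem \ref{QA} to each component of $\Sigma$ and sum, using the Cauchy--Schwarz inequality. For the totals we get
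\begin{equation}\label{XYZ}
Y\le\sqrt{2XZ}+\kappa,
\end{equation}
with $\kappa$ bounded.

A curve counted in $Z$ crosses the part of a collar between heights $1/2$ and $3/4$. Thus
$$Z\le4\,m!\sum_{b\in\CC}L_b\le8\,m!\,|\CC|\,W.$$
A curve counted in $X$ has length at least $1/4$ inside the $1/2$-neighborhood of the ends. A point of this neighborhood either lies over an unglued side, or is within horizontal distance $1/2$ of a vertical side of its rectangle. So the area of the neighborhood is at most the length of the unglued sides plus the number of all sides. Consequently
$$\mathbb E X\le16\,m!\,x_\CC,\qquad x_\CC=2\delta|\CC|W+\beta_\CC+\nu_\CC .$$
Here $\beta_\CC$ is the length of the sides in $\CC$ that face deleted cells, and $\nu_\CC$ is the number of sides in $\CC$. Note that
$$\sum_\CC x_\CC\le2\delta pW+14\delta pW+6p\le17\delta pW.$$

To estimate $Y$, fix an island over $V_b$ and a projection as in (b). Follow each bad leaf of $R_b$ until it leaves $G^{-1}(\Omega_\CC)$ or has met $k$ distinct $t$-edges. This initial arc lies in $\Omega_b'\subset T$. Lift it, measurably in the leaf, to an arc in $\hat\Omega$ starting in our island. In the first case the lift leaves every compact subset of $\hat\Omega$. In the second case it meets at least $k$ distinct edges, and one of them is removed with probability at least $1-(1-\delta)^k\ge1/2$. The lifts are disjoint. So by (A1), the expected width from the island to $\partial\Sigma$ is at least $y_b/4$. There are at least $m!/q$ islands over $V_b$, whence
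$$\mathbb EY\ge\frac{m!}{4q}\sum_{b\in\CC}y_b.$$
Together with \eqref{XYZ} this gives $\sum_{b\in\CC}y_b\le64q\sqrt{x_\CC|\CC|W}+4q\kappa$. Summing over the clusters,
$$\sum_by_b\le64q\sqrt{17\delta}\,pW+4q\kappa p.$$

Choose $\delta\le1/28$ with $64q\sqrt{17\delta}\le\eps/8$. At least $p/2$ cells are not deleted and have at most $24$ sides. If $W$ is large, one of them, $V_i$, satisfies $y_i\le\eps W/2$.

(d) Put $R=R_i$ and $\Omega'=\Omega'_i$. We may assume that $R$ has a good leaf. Then $\Omega'$ contains the sets $K_j$ at both ends of $R$. The complement $\hat\C\setminus\Omega'$ has a bounded number of components. Each is a continuum that stays away from the horizontal sides of $R$. So it either lies inside $R$, or meets $R$ only in sets that reach the vertical sides. In both cases the leaves that it meets form at most two intervals. Hence the leaves contained in $\Omega'$ fill a bounded number of bands $Q\subset R$, and all good leaves lie in these bands.

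Fix $s\le t$. The planar surface $\Omega'\setminus f^{-s}(K)$ has a bounded number of ends. Any $s$-leaves contained in it and lying over different $s$-edges are disjoint, essential, pairwise non-homotopic proper arcs. Therefore the number $M'$ of $s$-edges having an $s$-leaf inside $\Omega'$ is bounded.

Let $Q^\circ$ be $Q$ with a band of width $1$ removed on each side. An $s$-leaf that meets $Q^\circ$ and is not contained in $Q$ crosses one of the removed bands. By (A2), such $s$-leaves have measure at most $8$. Hence $Q^\circ\cap\{\xi_s\le14\}$ has $s$-area at most $2(8+28M')$.

A leaf in $Q^\circ$ that is not $s$-regular passes through a point of $\Gamma_s$ with $\xi_s\le13$. This point is at $s$-distance $1$ from the $s$-pieces, so the leaf has $s$-length at least $1$ inside $\{\xi_s\le14\}$. By (A1), these leaves have bounded measure. Altogether, the leaves of $R$ that are not $s$-regular have measure at most $\eps W/2$ plus a bounded quantity. This is at most $\eps W$ for large $W$.
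\end{proof}

\section{A combinatorial property}\label{comb}
Call an edge $e$ {\it free} if $R(e)$ contains a closed band of width $11$ that is disjoint from $f^{-1}(K)$.

\begin{lemma}\label{nonfree}
The edges of length at least $13$ that are not free have total length at most $CW$, where $C=C(N)$.
\end{lemma}
\begin{proof}
Such an edge $e$ has at least $|e|/26$ disjoint bands of width $13$ in its rectangle. The central closed band of width $11$ of each of them contains a point $z\in f^{-1}(K)$. Assign the band to a horizontal side at distance at most $1$ from $z$. Suppose that this side is at $K_j$.

Write the band as $(0,13)\times(0,2)$ with this side at the bottom. Lifting and reflecting gives a holomorphic map $(0,13)\times(-2,2)\to\hat\A_j$. Let $I$ be the image of $[1,12]\times\{0\}$, an arc of the middle circle. By the Schwarz lemma, all points of $I$ are within an absolute hyperbolic distance of the lift of $z$. The map $\iota_1$ omits this lift. So at points mapped to $I$, the hyperbolic norm of its derivative is at most an absolute constant $\theta<1$.

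The leaves over $[1,12]$ form a family of width $11/2$ joining $I$ to the top of $\A_j$. If $I$ has length $l$ in the cylinder, any such family has width at most $l+2$. Thus $l>3$.

The arcs $I$ of different bands are disjoint. Comparing the hyperbolic lengths of the middle circles of $\hat\A_j^1$ and $\hat\A_j$, we see that each band assigned to $K_j$ contributes at least $3(\theta^{-1}-1)$ to $d_jW_{j+1}-W_j$. Now apply \eqref{gain}.
\end{proof}

\begin{lemma}\label{cut}
There is $C_0=C_0(N)$ such that every non-vertex point of $\partial V_0$ is joined to $\infty$ by a simple path in $\Gamma$ whose edges of length at least $13$ have total length at most $C_0W$.
\end{lemma}
\begin{proof}
(a) For every free edge $e$, the rectangle $R(e)$ contains a $1$-leaf joining its horizontal sides. Indeed, let $Q$ be a closed band of width $11$ in $R(e)$ that misses $f^{-1}(K)$, and let $Q^\circ$ be its central band of width $9$. A leaf in $Q^\circ$ is essential in $S_1$, so it crosses $\Gamma_1$ and has $1$-length at least $2$. By (A1), $Q^\circ$ has $1$-area at least $18$. So the $1$-leaves meeting $Q^\circ$ have measure at least $9$. By (A2), those that also leave $Q$ have measure at most $8$. Hence some $1$-leaf lies in $Q$. Being essential, it joins the two horizontal sides.

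(b) Let $H\subset\Gamma$ consist of all vertices, all non-free edges, and all edges that have a side in a cell with critical index. By Lemma \ref{nonfree} and \eqref{LW}, its edges of length at least $13$ have total length at most $C_0W$. Since $\partial V_0\subset H$, it suffices to show that $H$ connects $\partial V_0$ to $\infty$.

Assume the contrary. By planar duality, $\partial V_0$ is separated from $\infty$ by a simple cycle of the dual graph that uses no edge of $H$. This cycle passes through distinct cells $V_{j_1},\dots,V_{j_l}$ with non-critical indices, and crosses free edges $e_1,\dots,e_l$. In each $R(e_r)$ take a $1$-leaf given by (a). Truncate these $1$-leaves at a small height, and join consecutive ones inside the disks around the $K_{j_r}$ bounded by that height. We get a Jordan curve $\gamma$. It is homotopic to the dual cycle in the complement of $V_0$ and the vertices, so it surrounds $K_0$.

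Apart from the midpoints of the $1$-leaves, $\gamma$ lies in the $1$-cells of the sets $K_{j_r}$. These cells are mapped by $f$ conformally onto distinct cells, so $f$ is injective on their union. The midpoints are mapped to $\Gamma$. If two of them had the same image, so would their $1$-leaves, which we have just excluded. Thus $f$ is injective on $\gamma$. By the argument principle it is univalent inside $\gamma$. But $K_0$ contains a critical point, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof1}
1. Put $\eps=10^{-4}N^{-N}$. Let $n$ be a large even number, to be fixed in steps 4 and 6 in terms of $N$ only, and put $t=np$. We assume that $W$ is large in terms of $N$ and $n$, and we seek a contradiction. The constants $C_1,C_2,C_3$ below depend on $N$ but not on $n$.

Take $V_i$ and $R$ from Proposition \ref{regular}. Write $R=(-4a,4a)\times(-1,1)$, with the chosen side of $V_i$ corresponding to the bottom, and put $R_r=\{(x,y)\in R:|x|<ra\}$. By \eqref{gain} and \eqref{LW},
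$$a\ge\frac{W}{192N^N}.$$
In particular, for each $s\le t$ the leaves of $R$ that are not $s$-regular have measure at most $a/50$.

2. {\bf Claim 1}. {\it For $s\le t$, each non-vertex point of $\partial V_0$ has at most $C_1$ preimages in $R_3$ under $f^s$.}

Let $\eta$ be the path from this point given by Lemma \ref{cut}. Each preimage is the starting point of a lift of $\eta$ that lies in $\Gamma_s\subset S$ and goes to $\infty$. No $s$-edge is met by two such lifts. A lift starting in $R_3$ crosses one of the two bands $3a<|x|<4a$, and so meets all its leaves.

Suppose that $l$ lifts cross the same band. An $s$-regular leaf of this band meets each of them in an $s$-edge of length at least $13$, and has $s$-length at least $1$ in the rectangle of that edge. The rectangles over all such edges of the $l$ lifts have total $s$-area at most $2lC_0W$. The $s$-regular leaves of the band have measure at least $a/2$. So (A1) gives
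$$\frac a2\cdot\frac{l^2}2\le2lC_0W,$$
that is, $l\le8C_0W/a$. This proves the claim.

3. The set $f^{-s}(A_0)$ is a union of $s$-collars, foliated by vertical segments of $s$-length $1$.

{\bf Claim 2}. {\it For $s\le t$, those of these segments that meet $R_2$ have total measure at most $C_2W$. In particular, $f^{-s}(A_0)\cap R_2$ has $s$-area at most $C_2W$.}

Indeed, such a segment either crosses one of the bands $2a<|x|<3a$, or ends at a point of $f^{-s}(\partial V_0)\cap R_3$. Segments of the first kind have measure at most $8/a$ by (A2). Those of the second kind have measure at most $C_1L_0\le2C_1W$ by Claim 1.

4. Let $B$ be a $(t/2)$-piece that meets $R_1$. It is not a component of $K$, so it is a continuum in $S$. Let $s(B)\in(t-p,t]$ be the time at which $B$ is mapped onto $K_0$. Between the times $t/2$ and $s(B)$ its orbit makes at least $n/2-1$ full turns along the cycle. Hence the $s(B)$-collar of $B$ has circumference at least
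$$2^{n/2-1}L_0\ge2^{n/2-1}W/D.$$
If $B\subset R_2$, then every vertical segment of this collar meets $R_2$. This contradicts Claim 2 once $2^{n/2-1}>N^NC_2$, which we require of $n$.

Therefore $B\not\subset R_2$. Being connected, $B$ meets every leaf of one of the two bands $a<|x|<2a$.

5. {\bf Claim 3}. {\it At most $C_3$ of the $(t/2)$-pieces meet $R_1$.}

Suppose that $B_1,\dots,B_l$ meet every leaf of the same band from step 4. On the leaf with coordinate $x$, start at the highest point of $B_k$ and go up until leaving the $s(B_k)$-cell of $B_k$. The leaf does leave this cell, because it tends to a component of $K$. Let $h_k(x)$ be the flat length of the arc so obtained.

This arc meets no other $B_{k'}$, since these are $s(B_k)$-pieces too. So the arcs for different $k$ are disjoint, and $\sum_kh_k(x)\le2$. On the other hand, the $k$-th arc crosses the $s(B_k)$-collar of $B_k$ inside $R_2$, so it has $s(B_k)$-length at least $1$. By the Cauchy--Schwarz inequality and Claim 2,
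$$\int\frac{dx}{h_k(x)}\le C_2W,\qquad\text{hence}\qquad\int h_k(x)\,dx\ge\frac{a^2}{C_2W},$$
where the integrals are taken over the band. Summing over $k$ gives $l\le2C_2W/a$. The claim follows.

6. We now also require $n/2\ge25(C_3+1)$. The sets $R_1\cap f^{-rp}(K)$, $0\le r\le n/2$, increase with $r$. By Claim 3 they change at most $C_3$ times. So they are equal for $25$ consecutive values of $r$. Below, $r$ ranges over these values.

For a leaf in $R_1$, let $\sigma$ be its maximal initial arc, from the bottom, that lies in $S_{rp}$. It does not depend on $r$. It either ends at a piece other than $K_i$ or is the whole leaf. In both cases it is essential in $S_{rp}$. So it meets $\Gamma_{rp}$, for the first time at a point $z_r$ on the boundary of the $rp$-cell of $K_i$.

Suppose that the leaf is $rp$-regular, but $\sigma$ is not contained in the $rp$-rectangle through $z_r$. Then $\sigma$ crosses one of the two outermost bands of width $1$ of that rectangle. The cell has at most $24D^n$ sides. So by (A2), the leaves for which this happens have measure at most $192D^n$.

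The leaves of $R_1$ have measure $2a$, and $25(a/50+192D^n)<2a$ for large $W$. Hence we can choose a leaf such that, for each of our $25$ values of $r$, the arc $\sigma$ lies in a single $rp$-rectangle and joins its horizontal sides.

Then $f^{rp}(\sigma)$ is properly homotopic in $S$ to a leaf starting at $K_i$ and crossing one of the at most $24$ sides of $V_i$. Two values $r<r'$ give the same side. Put $\beta=f^{rp}(\sigma)$ and $u=(r'-r)p$. We have found a proper arc $\beta\subset S_u$, essential in $S$ and with ends at $K$, such that $f^u(\beta)$ is properly homotopic to $\beta$ in $S$.

7. Lift $\beta$ to the universal covering disk of $S$. Its ends tend to two arcs of the ideal boundary with disjoint closures. The double of the disk across these two arcs is an annulus. Let $\lambda_S(\beta)$ be the length of its closed geodesic. This number depends only on the proper homotopy class of $\beta$. Define $\lambda_{S_u}(\beta)$ in the same way.

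Since $f^u:S_u\to S$ is a covering,
$$\lambda_{S_u}(\beta)=\lambda_S(f^u(\beta))=\lambda_S(\beta).$$
On the other hand, $S_u$ and $S$ coincide near $K$. So the inclusion lifts, and extends by reflection, to a holomorphic homotopy equivalence between the two annuli. It is not onto, because $S_u\ne S$. The Schwarz lemma gives $\lambda_S(\beta)<\lambda_{S_u}(\beta)$, a contradiction. Thus
\begin{equation}\label{bound}
W\le C(N).
\end{equation}

8. It remains to construct the polynomial-like map. The half $\{y<1/2\}$ of $\A_j$ projects injectively onto the annulus between $K_j$ and the closed geodesic of $S$ around $K_j$. Let $U$ be the disk bounded by this geodesic, so that $U\cap K=K_j$. Let $U'$ be the component of $f^{-p}(U)$ containing $K_j$. Then $f^p:U'\to U$ is proper of degree $D$, and $U'\setminus K_j$ is the projection of the half $\{y<1/2\}$ of $\A^p_j$.

The hyperbolic norm of the derivative of $\iota_p$ has mean $1/D\le1/2$ on the middle circle. By \eqref{bound}, for each $y_0<1$ the set $\{|y|\le y_0\}\subset\hat\A_j^p$ has hyperbolic diameter bounded in terms of $N$ and $y_0$. A normal families argument then bounds this norm there by some $\theta(N,y_0)<1$. So on this set $\iota_p$ multiplies the distance to the middle circle by at most $\theta(N,y_0)$. The covering $\A_j^p\to\A_j$ induced by $f^p$ preserves this distance.

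Take $y_0=1/2$. We see that $\overline{U'}\setminus K_j$ lies in the projection of $\{y\le h\}\subset\A_j$, where $h=h(N)<1/2$. Hence $f^p:U'\to U$ is polynomial-like of modulus at least $(1/2-h)/C(N)$. Every point of $U'\setminus K_j$ moves away from the middle circle under iteration until it leaves $U'$. So the filled Julia set is $K_j$. \qed

\begin{remark}\label{pull}
The same contraction, with $y_0$ close to $1$, shows the following. Let $V\supset K_j$ be a Jordan domain whose closure misses $K\setminus K_j$. Then the components of $f^{-mp}(V)$ containing $K_j$ converge to $K_j$ as $m\to\infty$.
\end{remark}

\section{Proof of Theorem \ref{nest}}
1. Write $K^n_j=f^j(K^n)$. By primitivity, $p_n$ divides $p_{n+1}$. The orbit of $K^1$ contains finitely many critical points. So for some $n_0$, every critical point in the orbit of $K^{n_0}$ lies in $J_\infty$. Then all critical values of the renormalization of level $n_0$ lie in $J_\infty\cap K^{n_0}$. By the Straightening Theorem \cite{DH}, this renormalization is quasiconformally conjugate, near its filled Julia set, to a polynomial.

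Moduli are quasi-invariant under the conjugacy, and the domains constructed in step 2 shrink to points. So it suffices to treat a polynomial $f$, of degree $d$, with all critical values in $J_\infty$. For such $f$, Theorem \ref{main} applies with $N=d$ at every level with $p_n\ge2$. Let $U^n_j$ be the disks from step 8 of Section \ref{proof1}. By \eqref{bound}, the moduli of the annuli $U^n_j\setminus K^n_j$ stay away from zero.

2. Suppose that some nested sequence $K^n_{j_n}$ has a non-degenerate intersection $X$. Then all $U^n_{j_n}$ contain a fixed neighborhood of $X$, which therefore misses all other small Julia sets of level $n$. For large $n$ this neighborhood contains $K^n_{j_n}$. But $K^n_{j_n}$ contains at least two small Julia sets of level $n+1$, a contradiction. By K\"onig's lemma, (2) follows.

The geodesic $\partial U^n_0$ has bounded length. By the collar lemma, $U^n_0$ is separated from the other $K^n_j$ and from $\infty$ by an annulus of definite modulus. Hence
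$$\diam U^n_0\le C\dist\Bigl(K^n_0,\bigcup_{j\ne0}K^n_j\Bigr)\to0 .$$
This proves (1).

3. The postcritical set lies in the Cantor set $J_\infty$, which contains no periodic points. So all cycles are repelling, and the Julia set $J$ is a full continuum without interior. In particular, the intersection of two subcontinua of $J$ is connected, and every subcontinuum is full.

We use a theorem of Kiwi \cite{Ki}. If a polynomial has a connected Julia set $J$ and no irrationally indifferent cycles, then $J$ has an upper semicontinuous decomposition into continua, called {\it fibers}, with the following properties. The quotient is locally connected, $f$ maps fibers to fibers, and each fiber is either a point or wandering. We show that in our case all fibers are points.

4. Fix $n$ and put $F=f^{p_n}$. No fiber $Y$ meets two different sets $K^n_i$ and $K^n_j$. Otherwise $Y$ is wandering, and the continuum $K^n_i\cup Y\cup F(Y)$ has a disconnected intersection with $K^n_j$.

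So the union of the fibers that meet $K^n_j$ is a full continuum missing the other small Julia sets of level $n$. It is mapped into itself by $F$. By Remark \ref{pull} it equals $K^n_j$. Thus every small Julia set is a union of fibers. By (2), the fibers meeting $J_\infty$ are points.

5. Let $Y$ be any fiber and $y\in Y$. Suppose first that the orbit of $y$ has a limit point outside $J_\infty$. The fiber of this point has a Jordan neighborhood disjoint from $J_\infty$, hence from the postcritical set. By upper semicontinuity, $f^s(Y)$ lies in a fixed compact subset of this neighborhood for infinitely many $s$. The univalent pull-backs of this compact set shrink to points, so $Y=\{y\}$.

Otherwise the orbit of $y$ converges to $J_\infty$. Then for each $n$ it eventually stays in the domains of the renormalization of level $n$. So it enters some $K^n_{j_n}$, at a first time $s_n$. By step 4, $f^{s_n}(Y)\subset K^n_{j_n}$. If the nondecreasing sequence $s_n$ is bounded, an iterate of $Y$ lies in $J_\infty$, and $Y$ is a point.

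Let $s_n\to\infty$. The pull-back of $U^n_{j_n}$ to $Y$ under $f^{s_n}$ has degree at most $d$, by (B) of Section \ref{prel}. So it contains an annulus of definite modulus around $Y$. If $Y$ is not a point, these pull-backs contain a fixed disk around $y$. The image of this disk under $f^{s_n}$ then lies in $U^n_{j_n}$, and so does not cover $J$. This is impossible for large $n$, since $y\in J$.

Hence $J$ is locally connected. It is therefore a dendrite, and so are its subcontinua $K^n$. This proves (3) and the last assertion. \qed

\section{Final remarks}
1. The constant $\mu(N)$ depends neither on the period nor on the degree of $f$. In Theorem \ref{nest}, the bound for large $n$ depends on $f$ only through the degree and the dilatation of one straightening.

2. The point $\infty$ is essential in Claim 1, where all lifts of the path $\eta$ must leave the channel. We do not obtain a bound that is uniform over all rational maps of a given degree. Nor do we obtain a uniform bound for polynomials whose critical values are spread over several cycles. Theorem \ref{nest} covers both kinds of maps individually.

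3. Without primitivity the conclusions of Theorem \ref{nest} fail already for quadratic polynomials \cite{So}. Indeed, two small Julia sets that touch at a periodic point are separated by an invariant channel, which is exactly what step 7 of Section \ref{proof1} rules out.

\end{document}
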